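\documentclass[12pt,a4paper]{article}

\usepackage[fleqn,reqno]{amsmath}
\usepackage{amssymb,amsthm}

\newcommand{\dee}{{\mathrm d}}
\newcommand{\imag}{{\mathrm i}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fsp}{\mathfrak{sp}}

\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}

\title{Semi-global symplectic invariants of\\ algebraic integrable systems are global}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that a smooth symplectic equivalence of two algebraic integrable systems, given only near a non-degenerate fibre of rank zero without elliptic components, reparameterises the integrals by an algebraic map. This holds in any number of degrees of freedom and needs no genericity assumption. If both systems are algebraically completely integrable, then they are globally isogenous. Thus the invariants of a single focus-focus or saddle fibre determine such a system up to finite coverings and a magnetic term. Under a transcendence or a monodromy hypothesis we prove similar results for the Birkhoff normal form. The proofs combine the Ax--Schanuel theorem with the logarithmic singularities of the actions. We finish with the consequences for the spherical pendulum.
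\end{abstract}

\section{Introduction}

Most integrable systems of classical mechanics are algebraic: phase space, symplectic form and integrals are given by polynomial equations. The theory of their symplectic invariants, however, is a smooth theory. Two systems with $n$ degrees of freedom and energy-momentum maps $F$, $F'$ are called equivalent near a compact singular fibre if
\begin{equation}\label{eqn:equiv}
   F' \circ \Psi = \Phi \circ F
\end{equation}
for a $C^\infty$ symplectomorphism $\Psi$ defined near that fibre and a local $C^\infty$ diffeomorphism $\Phi$ of $\R^n$. Invariants for this equivalence were found by Dufour, Molino and Toulet \cite{DMT} for $n=1$, by V\~u Ng\d{o}c \cite{VN} for a simple focus-focus fibre, by Dullin and V\~u Ng\d{o}c \cite{DVN} for hyperbolic-hyperbolic points, and by Pelayo and Tang \cite{PT} for multiply pinched tori. They are power series, and they enter the classification of semitoric systems \cite{PVN}. In the smooth category they say nothing about the system away from the fibre.

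Dullin \cite{Dullin} computed the invariant of the spherical pendulum, and proposed to approach the classification of integrable systems through further examples. These now include the Euler top \cite{PD}, spin-oscillators and coupled angular momenta \cite{ADH1,ADH2}, and the champagne bottle \cite{Christov}. A computation of this kind can tell two given systems apart. It leaves open what it means for two systems when all their invariants agree. Here we answer this question for algebraic systems.

Let the fibre be non-degenerate, of rank zero, and without elliptic components. Our main result, Theorem~\ref{theo:main}, is that {\em the map $\Phi$ in \eqref{eqn:equiv} is algebraic}. The dimension, the mixture of hyperbolic and focus-focus components, and the number of singular points on the fibre are arbitrary. The systems need not have a circle action, and they need not be solvable in Abelian functions. When they are so solvable, we show in Theorem~\ref{theo:isog} that the two complex phase spaces have a common finite covering on which all the flows agree. So an equivalence near one real separatrix forces a global algebraic one. Theorem~\ref{theo:BNF} gives corresponding results for two Hamiltonians that have the same Birkhoff normal form, or are the same function of the actions near one regular torus.

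Two kinds of actions are preserved by an equivalence: the real actions $I$ of the Liouville tori, and the imaginary actions $J$ of the cycles that vanish at the equilibrium. That both are periods of the complexified system is a central point of \cite{Dullin}. The conditions $J = J'\circ\Phi$ and $I = I'\circ\Phi$ are more than $n$ equations for the $n$ components of $\Phi$. We show that a transcendental solution can exist only if the graph of $I\circ J^{-1}$ and its derivative is covered by algebraic curves. This step rests on the Ax--Schanuel theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}; for the case of periods see also Bakker and Tsimerman \cite{BT}. We then rescale at the critical value. In the limit the curves give rise to real straight lines along which the period lattice is constant. Such lines cannot exist, because every singular point makes a positive contribution to the volume of the nearby tori.

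The simplest case of our theorem is implicit in \cite{Dullin}. For the ordinary pendulum $\partial I/\partial J$ is shown there to be the period ratio of an elliptic curve, up to a factor. For two systems of this kind the modular function then gives an algebraic relation between the energies. Fran\c{c}oise and Tarama \cite{FT} related the Birkhoff normal form of the Euler top to the global monodromy of its elliptic fibration. The closest extension theorem known to us is due to Hwang and Zhong \cite{HZ}: a holomorphic symplectic isomorphism between neighbourhoods of fibres of non-isotrivial elliptic K3 surfaces extends to a composition of isogenies. There whole complex fibres are identified by assumption. In \eqref{eqn:equiv} only real points are identified. The complex fibres may be non-compact or of general type, and most of their cycles may be invisible from the real separatrix.

\section{Algebraic Integrable Systems}

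An {\em algebraic integrable system} consists of a smooth irreducible quasi-projective variety $X$ of dimension $2n$, an algebraic symplectic form $\Omega$, and a regular map $F: X\to\C^n$ with independent commuting components, all defined over $\R$. The real phase space is $M = X(\R)$. Polynomial systems on $\R^{2n}$, on cotangent bundles of spheres and tori, and on coadjoint orbits of algebraic groups are of this form. So are systems involving real analytic algebraic functions such as square roots, since these become regular on a suitable variety \cite[chapter 8]{BCR}. A function is called algebraic if it satisfies a non-trivial polynomial equation. A prime always refers to a second system with the same $n$.

Over a Zariski open set $B\subset\C^n$ the map $F$ is a smooth, topologically locally trivial fibration with fibres $X_b$. The Hamiltonian vector fields of the integrals identify every tangent space of $X_b$ with $T_b^*B$. This defines a closed algebraic one-form on $X_b$ with values in $T_b^*B$, which we call the {\em flow time}. Its integral over a cycle $\gamma\in H_1(X_b,\Z)$ is a multivalued one-form $\theta_\gamma$ on $B$. This form is closed: up to sign a primitive is the integral of $\Omega$ over the cylinder swept out by $\gamma$. We call any such primitive an {\em action}, and omit the usual factor $1/2\pi$.

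Let $\cV$ be the complex vector space spanned by the constants, the coordinates $b_1,\dots,b_n$, and all actions. It is finite-dimensional, and $\pi_1(B)$ acts on it by analytic continuation. By the {\em connected monodromy group} of a representation of a fundamental group we mean the identity component of the Zariski closure of its image.

\begin{lem}\label{lem:PF}
The solvable radical of the connected monodromy group of $\cV$ is unipotent. After shrinking $B$, a basis $f_1,\dots,f_r$ of $\cV$ is the first row of a fundamental matrix $Y$ of an algebraic linear system $\dee Y=\omega Y$ on $B$ with regular singularities.
\end{lem}
\begin{proof}
Shrink $B$ so that the fibres have a simultaneous normal crossing compactification. Then $H_1(X_b,\C)$ is an extension of the homology of the compactified fibre by a representation with finite image. On the former the connected monodromy group is semisimple \cite[4.2.9]{HodgeII}. Hence $\cV$ has an invariant filtration on whose quotients the radical acts trivially. This proves the first claim, and it shows that the determinant of the monodromy is a character of finite order.

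By the regularity of the Gauss--Manin connection \cite{Deligne70} the forms $\theta_\gamma$, and therefore the $f_k$, have moderate growth. As the $f_k$ are linearly independent, there are partial derivatives $D_1=1,D_2,\dots,D_r$ for which $Y=(D_if_k)$ is generically invertible. By Cramer's rule the coefficients of $\dee Y\,Y^{-1}$ are quotients of determinants that have moderate growth and transform by the above character. So they are rational.
\end{proof}

\section{Relations between Action Integrals}\label{sec:AS}

We use the following descendant of the theorem of Ax \cite{Ax}. It is \cite[Theorem A]{BCFN}, and the sparseness of the group required there is \cite[Lemma 3.3]{Chiu}.

\begin{theo}[Ax--Schanuel]\label{theo:AS}
Let $G$ be a connected linear algebraic group whose solvable radical is unipotent. Let $\cP$ be an algebraic principal $G$-bundle with a flat algebraic connection whose leaves are Zariski dense. If $\Gamma$ is an irreducible analytic germ in a leaf, and its projection to the base is Zariski dense, then the Zariski closure of $\Gamma$ has dimension at least $\dim\Gamma+\dim G$.
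\end{theo}

Let $U\subset\C^n$ be open and connected, and let $\Phi:U\to\C^n$ be holomorphic and injective. We say that $\Phi$ {\em matches} $P$ with $P'$ if $P$ is a holomorphic immersion of $U$ into some $\C^N$,
\[
   P = P'\circ\Phi ,
\]
and the components of $P$ and $P'$ are branches of functions in $\cV$ and $\cV'$.

Let $Z\subset\C^n\times\C^n$ be the Zariski closure of the graph of $\Phi$. It is irreducible, and $\Phi$ is algebraic exactly when $\dim Z=n$. Let $Z^\circ$ be the part of $Z\cap(B\times B')$ where $Z$ is smooth and both projections are submersions. The set $U^\circ$ of those $b$ with $(b,\Phi(b))\in Z^\circ$ is the complement of a proper analytic subset of $U$, so it is dense and connected. Fix $b_0\in U^\circ$, and let $G$ be the connected monodromy group of $\pi_1(Z^\circ)$ acting on $\cV\oplus\cV'$. The projections are dominant, so the images of $\pi_1(Z^\circ)$ in $\pi_1(B)$ and $\pi_1(B')$ have finite index. Hence $G$ maps onto the connected monodromy groups of $\cV$ and $\cV'$, and its radical is unipotent.

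Let $\cP$ be the Zariski closure of the graph of $(Y,Y')$ over $Z^\circ$. For regular singularities the differential Galois group is the Zariski closure of the monodromy. Thus $\cP$ is a principal $G$-bundle over a finite covering of $Z^\circ$, and Theorem~\ref{theo:AS} applies to it. Near the given point over $b_0$ its points are $(b,b',Y(b)g,Y'(b')g)$ with $(b,b')\in Z^\circ$ and $g\in G$. We write them as $(b,b',g)$. These coordinates are transcendental, but by Lemma~\ref{lem:PF} the values of $gP$ and $\dee(gP)$ at $b$, and of $gP'$ at $b'$, are regular algebraic functions on $\cP$. Neither $\cP$ nor these functions change when $b_0$ is moved along a path in $U^\circ$.

\begin{lem}\label{lem:deform}
Suppose $\Phi$ matches $P$ with $P'$. For every $g\in G$ near the identity there is a unique holomorphic map $\Phi_g$ close to $\Phi$, defined near $b_0$, with
\begin{equation}\label{eqn:deform}
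    gP = (gP')\circ\Phi_g \,.
\end{equation}
It depends holomorphically on $g$. If $\Phi_g=\Phi$ for all these $g$, then $\Phi$ is algebraic.
\end{lem}
\begin{proof}
Let $\cY\subset\cP$ be the Zariski closure of the germ $\Gamma=\{(b,\Phi(b),1)\}$. It is irreducible, and $\dim\cY\ge n+\dim G$ by Theorem~\ref{theo:AS}. The algebraic equations $(gP)(b)=(gP')(b')$ hold on $\Gamma$, hence on $\cY$. Choose $n$ components of $P$ that are coordinates at $b_0$. By the implicit function theorem the corresponding $n$ equations define a manifold $b'=\Phi_g(b)$ in $\C^n\times\C^n\times G$, of dimension $n+\dim G$. It contains the germ of $\cY$, so for dimension reasons it equals this germ. Therefore all the other equations hold on it as well, which is \eqref{eqn:deform}.

If $\Phi_g=\Phi$, then the dominant map $\cY\to Z$ has rank $n$ on an open set, and so $\dim Z=n$.
\end{proof}

Call a holomorphic map $K$ on an open subset of $\C^n$ {\em ruled} if its one-jet graph
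\[
   \hat K=\{(j,K(j),\dee K(j))\}
\]
has the following property for some $d$: through each point of a dense subset of $\hat K$ there passes a germ of a complex curve that lies both in $\hat K$ and in an algebraic curve of degree at most $d$.

\begin{theo}\label{theo:dich}
Suppose $\Phi$ matches $P=(J,I)$ with $P'=(J',I')$, where $J$ is a coordinate system on $U$. Then $\Phi$ is algebraic, or $K=I\circ J^{-1}$ is ruled. In the second case, if $I=b_1$ and $I'=b_1'$, the curves can be chosen so that $K$ is constant on each of them.
\end{theo}
\begin{proof}
Assume $\dim Z>n$. Let $G_1\subset G$ be the subgroup that acts trivially on $\cV'$. For $g\in G_1$ near the identity \eqref{eqn:deform} reads $gP=P\circ\Phi^{-1}\circ\Phi_g$. Hence
\begin{equation}\label{eqn:gK}
    gI = K\circ gJ \qquad\text{near } b_0 .
\end{equation}
Put $b_0'=\Phi(b_0)$, and consider the fibre through $(b_0,b_0',1)$ of the algebraic projection $(b,b',g)\mapsto(b',Y'(b')g)$. Locally it is the manifold
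\[
   R=\{(b,b_0',g) : (b,b_0')\in Z^\circ,\ g\in G_1\}.
\]
By \eqref{eqn:gK} and its derivative, the rational map
\[
   \rho=\big(gJ,\ gI,\ \dee(gI)\,\dee(gJ)^{-1}\big)
\]
on $\cP$ sends a neighbourhood of $(b_0,b_0',1)$ in $R$ into $\hat K$. It is not constant there, because the fibre of $Z^\circ$ over $b_0'$ has positive dimension and $J$ is injective.

So the Zariski closure of the image has dimension $e\ge1$. There are points of $R$ arbitrarily close to $(b_0,b_0',1)$ at which $\rho|_R$ is a submersion to the smooth locus of this closure. Near their images the closure lies in $\hat K$, and intersecting it with $e-1$ general hyperplanes through such a point gives the required curve. The degrees are bounded independently of $b_0$, since only the fibres of one morphism and their images under one rational map occur. As $U^\circ$ is dense, $K$ is ruled.

If $I=b_1$ and $I'=b_1'$, then $gI=b_1$ for all $g$, and $b_1=b_1'$ on $Z$. So $gI$ is constant on $R$.
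\end{proof}

\section{Actions near the Separatrix}\label{sec:sep}

We call a compact connected component $L$ of a fibre of $F|_M$ an {\em unstable fibre} if all its singular points are non-degenerate without elliptic components, and one of them, denoted by $m$, has rank zero. Examples are tori with any number of focus-focus pinches, and saddle-saddle fibres of any complexity. We may assume $F(L)=0$.

By the analytic normal form of Vey \cite{Vey} (for arbitrary rank see \cite[section 1.2]{KO}), each point of $L$ is the centre of real analytic symplectic coordinates in which $F$, composed with an analytic diffeomorphism, is a product of the following factors:
\[
   p \ \ \text{(regular)},\quad qp \ \ \text{(hyperbolic)},\quad
   (q_1p_1+q_2p_2,\ q_1p_2-q_2p_1) \ \ \text{(focus-focus)}.
\]
In the first two cases put $(x,y)=(q,p)$. In the third use the pair $x=(q_1+\imag q_2)/\sqrt2$, $y=(p_1-\imag p_2)/\sqrt2$ together with its conjugate. Then $\Omega=\sum\dee x_i\wedge\dee y_i$. The integrals $z_i=y_i$ (regular) and $z_i=x_iy_i$ (singular) form a holomorphic coordinate system at $0\in\C^n$, and the flow time is
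\begin{equation}\label{eqn:time}
    \sum_{\rm singular}\frac{\dee x_i}{x_i}\otimes\dee z_i+\sum_{\rm regular}\dee x_i\otimes\dee z_i \,.
\end{equation}
Let $j=J(b)$ be the real normal form integrals at $m$. We use them as coordinates on the base. At $m$ all factors are singular, and by \eqref{eqn:time} the vanishing cycle on which $x_i$ turns once around zero has action $2\pi\imag z_i$. So the components of $J$ belong to $\cV$.

A {\em box} is a set $|x_i|,|y_i|<\delta$ in $M$ whose closure lies in such a chart. Cover $L$ by finitely many large boxes, one of them centred at $m$. Then cover it by finitely many small boxes, so small that any two which meet lie in a common large box. From now on $z_k$ runs through the singular integrals of all these boxes, and $\ell_k\ne0$ is the linear part of $z_k(j)$. If $j$ is small and real and no $z_k(j)$ vanishes, then the part of the fibre over $j$ that is near $L$ is a finite union of Liouville tori. The next lemma is the general form of an expansion familiar from \cite{DMT,VN,DVN}.

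\begin{lem}\label{lem:log}
The action of any cycle on one of these tori has the form
\begin{equation}\label{eqn:log}
     \sum_k c_k\, z_k\ln z_k + f ,
\end{equation}
with $c_k\in\Z$ and $f$ holomorphic near $0$.
\end{lem}
\begin{proof}
Each component of the intersection of the torus with a small box meets one of finitely many analytic sections $\sigma$ of $F$, defined near $j=0$. They are given by $x_i=\pm\delta/2$, $y_i=z_i/x_i$ in the singular factors and $x_i=0$, $y_i=z_i$ in the regular ones. So the cycle is homotopic to a chain of paths, each of which joins two such sections inside one large box. In the coordinates of this large box $(x_i\circ\sigma)(y_i\circ\sigma)=z_i$ for singular $i$. Since $\dee z_i(0)\ne0$, the function $x_i\circ\sigma$ is a unit or a unit times $z_i$. Integrating \eqref{eqn:time} along the chain gives $\theta_\gamma=\sum c_k\ln z_k\,\dee z_k$ plus a holomorphic form. The latter is closed because $\theta_\gamma$ is, and \eqref{eqn:log} follows.
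\end{proof}

Choose a real point at which no $\ell_k$ vanishes, a small complex ball $O$ centred there, and a small $\epsilon>0$. Consider the convex set
\[
    U=\{j=tu : 0<t<\epsilon,\ u\in O\}.
\]
Over its real points choose a continuous family of tori $T_j$ that meet the large box at $m$. Let $I=(I_1,\dots,I_n)$ be the actions of a basis of their cycles. By Lemma~\ref{lem:log} they are holomorphic on $U$, and the period matrix $\tau=\partial I/\partial j$ satisfies
\begin{equation}\label{eqn:scale}
\begin{aligned}
   \tau(tu) &= C\ln t+\tau^0(u)+O(t\ln t),\\
   \tau^0(u) &= C_0+\sum_k (c_k\otimes\ell_k)\ln\ell_k(u),
\end{aligned}
\end{equation}
uniformly on $O$. Here $c_k\in\Z^n$, and $C$, $C_0$ are constant matrices. Since $\tau$ is real at real points, so are $C$ and $\tau^0$.

The number $|\det\tau(j)|$ is the volume of $T_j$ measured in flow time. In Appendix~\ref{app:vol} we obtain from this

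\begin{lem}\label{lem:vol}
For real $u\in O$ and $\lambda=-\ln t\to\infty$,
\[
    |\det\tau(tu)|=\sum_a Q_a\big((\lambda-\ln|\ell_k(u)|)_{k\in E_a}\big)+o(1).
\]
Here $a$ labels the components of the intersections of $T_j$ with the large boxes, and $E_a$ contains one index $k$ for each hyperbolic or focus-focus factor of the box. The polynomial $Q_a$ is independent of $t$ and $u$ and has degree at most one in each variable. The coefficient $w_a$ of the product of all its variables is positive.
\end{lem}

This positivity is what excludes the second alternative of Theorem~\ref{theo:dich}.

\begin{lem}\label{lem:notruled}
The map $j\mapsto I(j)$ on $U$ is not ruled.
\end{lem}
\begin{proof}
Suppose it is. We first show that $\dee\tau^0$ is nowhere injective. Put $\tau^t(u)=\tau(tu)-C\ln t$, so that $\tau^t\to\tau^0$ uniformly. The affine map $(j,I,\tau)\mapsto(j/t,\tau-C\ln t)$ does not increase degrees. Given $u\in O$ we therefore find $t\to0$, points $u_t\to u$, and algebraic curves of degree at most $d$ with a branch at $(u_t,\tau^t(u_t))$ inside the graph of $\tau^t$. The irreducible analytic component over $O$ that contains this branch lies in the graph as well, and the areas of these components are locally bounded in terms of $d$. By Bishop's theorem \cite{Chirka} a subsequence converges to an analytic set of pure dimension one. This set contains $(u,\tau^0(u))$ and lies in the graph of $\tau^0$. It also lies in a limit of the projective curves, which is again an algebraic curve.

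On a branch of it each entry of $\tau^0$ is thus a rational function of a compact Riemann surface. By \eqref{eqn:scale} its differential is a constant linear combination of the forms $\dee\ell_k/\ell_k$, so it has at most simple poles. Such a function is constant. Hence $\tau^0$ is constant along a curve through $u$, and $\ker\dee\tau^0(u)\ne0$.

Next we use the classical argument for the linearity of the fibres of a Gauss map. On an open set of real points $\ker\dee\tau^0$ is a smooth real distribution of positive dimension. Write $\tau^0=DI^0$, where $I^0$ is $\sum c_k\ell_k\ln\ell_k$ plus a linear map. Let $v_1,v_2$ be sections of the distribution and $w$ a constant vector. Differentiating $D^2I^0(v_1,v_2)=0$ along $w$ gives $D^3I^0(v_1,v_2,w)=0$. Differentiating $D^2I^0(v_2,w)=0$ along $v_1$ then gives $D^2I^0(\partial_{v_1}v_2,w)=0$. So the distribution is integrable with affine leaves. In particular there are real $u$ and $v\ne0$ such that $\tau^0(u+sv)$ is constant for small real $s$.

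By \eqref{eqn:scale} this implies $|\det\tau(t(u+sv))|-|\det\tau(tu)|\to0$ as $t\to0$. Hence the sum in Lemma~\ref{lem:vol}, evaluated at $u+sv$, is a polynomial in $\lambda$ that does not depend on $s$. Call $a$ active if $\ell_k(v)\ne0$ for some $k\in E_a$. The components in the box at $m$ are active, because there the $\ell_k$ and their conjugates span all linear forms and $v$ is real. Let $r$ be the largest size of $E_a$ for active $a$. Differentiating with respect to $s$ and taking the coefficient of $\lambda^{r-1}$ gives
\[
   \sum_{a\ {\rm active},\ |E_a|=r} w_a\sum_{k\in E_a}\Re\,\frac{\ell_k(v)}{\ell_k(u)+s\ell_k(v)}=0 .
\]
The left hand side is a rational function of $s$, so it vanishes identically. Multiply it by $s$ and let $s\to\infty$. Each term with $\ell_k(v)\ne0$ tends to $w_a>0$, and the others are zero. This is a contradiction.
\end{proof}

\section{Semi-global Symplectic Equivalence}

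The maps in \eqref{eqn:equiv} are only smooth. Before Section~\ref{sec:AS} can be applied we have to remove the flat terms from $\Phi$. Note that $L'=\Psi(L)$ is an unstable fibre of $F'$, with the rank zero point $m'=\Psi(m)$.

\begin{lem}\label{lem:analytic}
If \eqref{eqn:equiv} holds near an unstable fibre, then $J=J'\circ\Phi$ near $0$, after a linear change of $J'$. In particular $\Phi$ is analytic.
\end{lem}
\begin{proof}
Let $z_i$ and $z_i'$ be the integrals at $m$ and $m'$. By \eqref{eqn:equiv} the Taylor series of $z_i'\circ\Psi$ at $m$ is a formal series $\varphi_i(z_1,\dots,z_n)$. Its Hamiltonian vector field $\sum_k\partial_k\varphi_i(z)X_{z_k}$ acts semisimply on jets of every order, because that of $z_i'=x_i'y_i'$ does. It is also the sum of the semisimple field $\sum_k\partial_k\varphi_i(0)X_{z_k}$ and a commuting nilpotent one. The nilpotent part must vanish, so $\varphi_i$ is linear. After a linear change of $J'$ we thus have $\Phi(j)=j+O(|j|^\infty)$ in the coordinates $J$ and $J'$.

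Let $\Delta(j)$ be the product of all the functions $z_k$ and $z_k'$ of both systems. In a small real ball the set $\Delta\ne0$ is dense and has finitely many components \cite{BM}. It suffices to show that $\Phi$ is the identity on each component whose closure contains $0$. On such a component $\Phi$ is analytic. Indeed, $\Psi$ maps Liouville tori to Liouville tori and preserves their actions, and these are analytic local coordinates.

By curve selection \cite{BM} the component contains an analytic arc $j(t)$, $t>0$, with $j(0)=0$. For a large integer $\mu$ consider the points $j=j(t)+t^\mu\eta$ with $|\eta|\le2$ and $t$ small. Every $z_k$ and $z_k'$ is then a power of $t$ times an analytic unit in $(t,\eta)$, so these points lie in the same component. If $|\eta|\le1$, then $\Phi(j)$ is again such a point with the same $t$. Take the tori through one fixed section $\sigma$ as in Lemma~\ref{lem:log}. Let $I$ be a basis of their actions and $I'$ the actions of their images, so that $I=I'\circ\Phi$.

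By Lemma~\ref{lem:log} the first derivatives of $I$ and $I'$ with respect to $j$ are $O(\ln t)$, and the second derivatives grow at most like a power of $1/t$. Hence
\[
    I-I'=I'\circ\Phi-I'=O(t^\infty).
\]
By the same lemma $I-I'=f_0(t,\eta)+f_1(t,\eta)\ln t$ with $f_0$, $f_1$ analytic at $t=0$. Therefore $I=I'$, and
\[
    0=I(\Phi(j))-I(j)=\big(\tau(j)+O(t^\infty)\big)\big(\Phi(j)-j\big).
\]
The tori contain a piece of fixed volume around $\sigma$, so $|\det\tau|$ is bounded from below. As $\tau=O(\ln t)$, the matrix on the right is invertible for small $t$. Thus $\Phi(j)=j$ on an open set, and by analyticity on the whole component.
\end{proof}

\begin{theo}\label{theo:main}
Let $F$ and $F'$ be algebraic integrable systems, and let $L$ be an unstable fibre of $F$. Let $\Psi$ be a $C^\infty$ symplectomorphism from a neighbourhood of $L$ in $M$ onto an open subset of $M'$, and $\Phi$ a local $C^\infty$ diffeomorphism of $\R^n$, such that $F'\circ\Psi=\Phi\circ F$. Then $\Phi$ is analytic and algebraic near $F(L)$.
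\end{theo}
\begin{proof}
By Lemma~\ref{lem:analytic}, $\Phi$ extends to a biholomorphic germ with $J=J'\circ\Phi$. Let $U$, $T_j$ and $I$ be as in Section~\ref{sec:sep}, and let $I'$ be the corresponding actions of the tori $\Psi(T_j)$. Then $I=I'\circ\Phi$ at the real points of $U$, and by analytic continuation on all of $U$. So $\Phi$ matches $(J,I)$ with $(J',I')$. By Lemma~\ref{lem:notruled} the map $I\circ J^{-1}$ is not ruled. By Theorem~\ref{theo:dich}, $\Phi$ is algebraic on $U$, and hence near $0$.
\end{proof}

{\bf Remarks:}
1) Neither elliptic components nor positive rank can be allowed. Near its stable equilibrium, or near a regular orbit, the pendulum is equivalent to the harmonic oscillator, and $\Phi$ is a transcendental elliptic integral. Products with other systems give examples in every dimension.
2) Since $\Phi$ is algebraic, the identity $I=I'\circ\Phi$ can be continued along every path in $Z^\circ$. So the complex monodromy representations generated by the real actions of the two systems agree on a common finite covering of Zariski open parts of their bases.
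3) If one of the real actions is an algebraic function of $F$, for instance an angular momentum, then the corresponding action is an algebraic function of $F'$. Hence the invariants detect algebraic circle symmetries.
4) No non-splitting condition was used. The bifurcation diagrams of different singular points of $L$ may be different.

\section{Isogenies}

We call $F$ {\em algebraically completely integrable} if, after shrinking $B$, the variety $F^{-1}(B)$ is a Zariski open subset of a torsor under a semi-abelian scheme $A\to B$, and the Hamiltonian vector fields of the integrals are translation invariant (compare \cite{AvMV}). A semi-abelian variety is an extension of an Abelian variety by $(\C^*)^r$. The case $r>0$ is needed for systems with a circle symmetry. We then have $A_b=T_b^*B/\Lambda_b$, where $\Lambda$ is the local system of the forms $\theta_\gamma$.

An {\em isogeny} between two such systems consists of a smooth irreducible variety $\Sigma$ with \'etale maps to $B$ and $B'$, a semi-abelian scheme over $\Sigma$, and dominant rational maps $\psi$ and $\psi'$ from this scheme to $X$ and $X'$. They are required to cover the maps of the bases, to be isogenies followed by translations on the fibres, and to satisfy
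\[
    \psi^*\Omega-\psi'^*\Omega'=\beta
\]
for the pull-back $\beta$ of a closed algebraic two-form on $\Sigma$. The magnetic term $\beta$ does not affect the flow of any function on $\Sigma$. If it vanishes we call the isogeny {\em symplectic}. An {\em algebraic Lagrangian section} is a Lagrangian subvariety of $X$ that dominates $\C^n$. An example is a cotangent fibre on which the integrals are independent.

Finally, a {\em flat direction} of $F$ is a local holomorphic vector field $v\ne0$ on $B$ such that $\theta_\gamma(v)$ is constant for every $\gamma$.

\begin{lem}\label{lem:isog}
Let $F$ and $F'$ be algebraically completely integrable, and suppose $F$ has no flat direction. Let $\Phi$ be algebraic and match $n$ independent actions of $F$ with actions of $F'$. Then there is an isogeny for which $\Sigma$ covers a Zariski open part of $Z$. If both systems have algebraic Lagrangian sections, it can be chosen symplectic.
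\end{lem}
\begin{proof}
Start with $\Sigma=Z^\circ$, which is \'etale over both bases. We shrink $\Sigma$ and pass to finite coverings when necessary. Both $\Lambda$ and $\Lambda'$ are sheaves of one-forms on $\Sigma$. The local system $\Lambda_\Q\cap\Lambda'_\Q$ spans the general cotangent space by assumption.

The dual $H$ of $\Lambda_\Q$, with fibres $H^1(A_b,\Q)$, is an admissible variation of mixed Hodge structures of types $(1,0)$, $(0,1)$, $(1,1)$. Its weight one part $W$ is polarisable, and $H/W$ has finite monodromy. The Hodge bundle $\mathcal F^1$ consists of the invariant one-forms, so it is $T\Sigma$. Flat directions are precisely the non-zero local flat sections of $\mathcal F^1$. We use two standard facts. First, $W$ is a semisimple local system \cite[4.2.6]{HodgeII}. Second, the global flat sections of an admissible variation form a constant sub-variation (the theorem of the fixed part \cite{HodgeII,SZ}). A non-zero mixed Hodge structure of the above types has $\mathcal F^1\ne0$. Since there is no flat direction, $H$ therefore has no non-zero subsystem with finite monodromy.

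Let $\cA\subset H$ be the annihilator of $\Lambda_\Q\cap\Lambda'_\Q$. At a general point $\cA_\C\cap\mathcal F^1=0$. By semisimplicity $\cA\cap W$ is the image of a flat rational projector of $W$. Its Hodge components are flat, by the theorem of the fixed part. The component of type $(1,-1)$ has as image a flat subbundle of $\mathcal F^1$, so it vanishes, and so does its conjugate. Thus $\cA\cap W$ is a Hodge substructure of weight one that does not meet $\mathcal F^1$, and it must be zero. Then $\cA$ embeds in $H/W$ and has finite monodromy, so $\cA=0$. This means $\Lambda_\Q\subset\Lambda'_\Q$. A flat direction of $F'$ would now be one of $F$, so by symmetry $\Lambda_\Q=\Lambda'_\Q$.

This equality respects the Hodge filtrations, which are given by the kernel of $\Lambda_\C\to T^*\Sigma$. It respects the weights too. Indeed, the semisimple system $W$ has no factor with finite monodromy, so the toric part of $\Lambda_\Q$ is its largest subsystem with finite monodromy, and likewise for $\Lambda'_\Q$. By Deligne's equivalence between semi-abelian varieties and mixed Hodge structures of these types \cite[10.1.3]{HodgeIII}, at each point of $\Sigma$ multiplication by some integer $e>0$ on the cotangent space is induced by an algebraic isogeny. Choose a point that is generic over a countable field of definition. Homomorphisms of semi-abelian varieties are defined over a finite extension of the ground field, so the isogeny at this point extends to $\chi:A\to A'$ over a covering of an open part of $\Sigma$. Its action on $\Lambda$ is flat, hence equal to $e$ everywhere.

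Choose algebraic sections $\sigma:\Sigma\to X$ and $\sigma':\Sigma\to X'$, and put
\[
    \psi(a)=ea+\sigma,\qquad \psi'(a)=\chi(a)+\sigma' .
\]
Lifted to $T^*\Sigma$, these maps send $\theta$ to the result of flowing for time $e\theta$ from $\sigma$ and $\sigma'$, respectively. As in the construction of action-angle variables \cite{Duistermaat}, the pull-backs of $\Omega$ and $\Omega'$ are the same multiple of the canonical form, plus $\sigma^*\Omega$ and $\sigma'^*\Omega'$. So $\beta=\sigma^*\Omega-\sigma'^*\Omega'$, and this is zero for Lagrangian sections.
\end{proof}

\begin{theo}\label{theo:isog}
If two algebraically completely integrable systems are equivalent in the sense of \eqref{eqn:equiv} near one unstable fibre $L$, then they are isogenous, and the correspondence between their bases extends $\Phi$. If both have algebraic Lagrangian sections, the isogeny can be chosen symplectic.

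Suppose in addition that the regular fibres in a neighbourhood of $L$ are connected, and that real branches of the two sections cross a regular orbit in $L$ and its image under $\Psi$ transversally. Then $\Psi$ can be replaced by an analytic and algebraic symplectomorphism that satisfies \eqref{eqn:equiv} near $L$ with the same $\Phi$.
\end{theo}
\begin{proof}
A flat direction of $F$ is a flat section of $\mathcal F^1$, so it can be continued to a point of $U$. There it is a constant vector $v\ne0$ in the coordinates $j$, and $\partial_vI$ is constant. Then $I$ is affine and $\partial I/\partial j$ is constant on the lines parallel to $v$, contrary to Lemma~\ref{lem:notruled}. So the first part follows from Theorem~\ref{theo:main} and Lemma~\ref{lem:isog}.

For the second part let $\sigma$, $\sigma'$ be the real branches. The Lagrangian sections $\Psi\circ\sigma$ and $\sigma'\circ\Phi$ pass through the same regular orbit. They therefore differ by the time one flow of a smooth function of $F'$. Composing $\Psi$ with this flow we achieve $\Psi\circ\sigma=\sigma'\circ\Phi$. Since $\Psi$ intertwines the flows, its graph over the orbits through $\sigma$ lies in the closure of the image of $(\psi,\psi')$, a variety of dimension $2n$. These orbits are dense near $L$, so the whole graph lies in this variety. A $C^\infty$ map with this property is locally semi-algebraic, hence analytic and algebraic \cite[chapter 8]{BCR}.
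\end{proof}

{\bf Remarks:}
1) The fibres near a focus-focus fibre are connected, so the second part covers the setting of \cite{VN} and \cite{PT}.
2) The invariants cannot see the magnetic term. If $\alpha$ is a one-form on a ball in the base, then the flow for time $\alpha$ is an equivalence between $\Omega$ and $\Omega\pm F^*\dee\alpha$.

\section{Birkhoff Normal Form}

The foliation has no invariants near a regular torus or an elliptic equilibrium, but the Hamiltonian does. Let $H=b_1$ and $H'=b_1'$ be the Hamiltonians. We say that they have {\em the same normal form} if
\begin{equation}\label{eqn:BNF}
     H=K(I),\qquad H'=K(I')
\end{equation}
for one germ $K$, where $I$ and $I'$ each consist of $n$ actions with independent differentials. For vanishing cycles this says that the Birkhoff normal forms at two non-degenerate equilibria agree. For real cycles it says that near two regular tori there is a symplectomorphism which preserves the Hamiltonians and the tori. In either case $\Phi=I'^{-1}\circ I$ matches $(I,H)$ with $(I',H')$.

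Let $V$ be the space of one-forms spanned by all analytic continuations of $\dee I_1,\dots,\dee I_n$. We say that the monodromy is {\em large} if $\dim V>n$ and the connected monodromy group of $V$ is the full symplectic group of some symplectic form on $V$.

\begin{theo}\label{theo:BNF}
Let two algebraic integrable systems have the same normal form. Then $\Phi=I'^{-1}\circ I$ is algebraic in each of the following cases:

(a) $n=2$, and some regular level curve of $K$, or of an analytic continuation of $K$, is not algebraic;

(b) both systems have large monodromy.

\noindent
If moreover both systems are algebraically completely integrable and $F$ has no flat direction, then they are isogenous. In case (b) there is never a flat direction.
\end{theo}
\begin{proof}
(a) If $\Phi$ is not algebraic, then by Theorem~\ref{theo:dich} the level curves of $K$ through a dense set of points are algebraic of degree at most $d$. At these points the Wronskian of the monomials of degree at most $d$, taken along the vector field $(-\partial_2K,\partial_1K)$, vanishes. It is analytic, so it vanishes identically, also for any continuation of $K$. Then all regular level curves are algebraic.

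(b) We first observe that a local vector field $v$ with $\theta(v)$ constant for all $\theta\in V$ is zero. For this consider the linear forms on $V$ that lie in the image of $T_bB\to V^*$ for all $b$ in an open set. This rank condition persists at general points under analytic continuation. So these forms make up a monodromy invariant subspace of dimension at most $n<\dim V$, which is zero by irreducibility. Hence $\dee I(v)=0$ and $v=0$. The same holds for $V'$.

Let $\xi$ be in the Lie algebra of $G$. Differentiating \eqref{eqn:deform} at the identity gives
\begin{equation}\label{eqn:inf}
     \xi P-(\xi P')\circ\Phi=\dee P'(v_\xi)\circ\Phi
\end{equation}
for a vector field $v_\xi$. Take $P=(I,H)$, and let $\nu_i(b)=\partial_iK(I(b))$ be the frequencies. Since $\xi H=\xi H'=0$ we have $\dee H'(v_\xi)=0$, and with \eqref{eqn:BNF} this gives
\begin{equation}\label{eqn:freq}
     \sum_i\nu_i(b)\big((\xi I_i)(b)-(\xi I_i')(\Phi(b))\big)=0 .
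\end{equation}

Let $\mathfrak g$ be the Lie algebra induced by $G$ on the space of primitives of $V$ and $V'$. Its image in $\fsp(V)\times\fsp(V')$ projects onto both simple factors. So the image is the product or the graph of an isomorphism. The kernel consists of maps with values in the constants. By Levi's theorem the image lifts to a subalgebra $\mathfrak s\subset\mathfrak g$, and by complete reducibility there are linear $\mathfrak s$-equivariant choices of primitives $\theta\mapsto f_\theta$ and $\theta'\mapsto f'_{\theta'}$. For each $b$ define the non-zero vectors
\[
     w=\sum\nu_i(b)\,\dee I_i\in V,\qquad w'=\sum\nu_i(b)\,\dee I_i'\in V',
\]
where the $\nu_i(b)$ are treated as scalars. Then \eqref{eqn:freq} becomes
\begin{equation}\label{eqn:w}
     f_{\xi w}(b)=f'_{\xi w'}(\Phi(b)),\qquad \xi\in\mathfrak s .
\end{equation}
If $\mathfrak s$ were the product, then all $f_\theta$ would vanish, because $\fsp(V)w=V$. So $\mathfrak s$ is a graph. All automorphisms of $\fsp(V)$ are inner, and we may therefore identify $V'$ with $V$ as $\mathfrak s$-modules.

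Since $\dim V>n$, there is a fixed $\theta\ne0$ that is skew-orthogonal to all $\dee I_i'$, and hence to every $w'$. Wherever $w$ and $w'$ are linearly independent there is $\xi\in\fsp(V)$ with $\xi w=\theta$ and $\xi w'=0$, so that $f_\theta(b)=0$ by \eqref{eqn:w}. This cannot happen on an open set. Thus $w'=cw$ for all $b$. The factor $c\ne0$ is an eigenvalue of the fixed linear map $\dee I_i\mapsto\dee I_i'$, so it does not depend on $b$. Now \eqref{eqn:w} says that $f_\theta=cf'_\theta\circ\Phi$ for all $\theta\in V$.

Apply Lemma~\ref{lem:deform} again, this time to $P=(f_\theta)$ and $P'=(cf'_\theta)$ with $\theta$ running through a basis. The left hand side of \eqref{eqn:inf} is zero for $\xi\in\mathfrak s$ and constant for $\xi$ in the kernel. By the first observation $v_\xi=0$ for all $\xi$, and the left hand side is always zero. So the span of the pairs $(1,1)$ and $(f_\theta,cf'_\theta)$ is invariant under $\mathfrak g$, and hence under $G$. This gives $\Phi_g=\Phi$, and $\Phi$ is algebraic by Lemma~\ref{lem:deform}.

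The statement about isogenies follows from Lemma~\ref{lem:isog}.
\end{proof}

{\bf Remarks:}
1) In case (a) nothing is assumed about the second system except that it is algebraic and integrable.
2) The Neumann system on $S^n$ with distinct coefficients $a_0<\dots<a_n$ has large monodromy. The differentials of its actions are periods of a hyperelliptic curve of genus $n$, branched at the $a_i$ and at $n$ points that move freely with the integrals \cite{DRVW}. Let the two sets of points interlace, and move each free point around its neighbours. This gives the squares of the Dehn twists in a chain of $2n$ cycles, and their logarithms generate $\fsp(2n)$.

\section{The Spherical Pendulum}

The spherical pendulum is algebraically completely integrable. Its group $A_{h,j_2}$ is an extension by $\C^*$ of the elliptic curve
\begin{equation}\label{eqn:curve}
     w^2=2(1-\zeta^2)(h+1-\zeta)-j_2^2 ,
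\end{equation}
see \cite{BC,Audin}. Here $j_2$ is the angular momentum, and the energy $h$ is zero at the focus-focus point. With $\hat\jmath=j_1+\imag j_2$, the Birkhoff normal form, the non-trivial action (in our normalisation) and the invariant found in \cite{Dullin} are
\begin{align*}
    h &= j_1+\tfrac1{16}(j_1^2+3j_2^2)+\dots,\\
    I_1 &= 8-2\pi|j_2|+j_2\arg\hat\jmath-j_1\ln|\hat\jmath|+j_1+S(j_1,j_2),\\
    S &= j_1\ln32+\tfrac3{32}(j_1^2+3j_2^2)+\dots\,.
\end{align*}
We can now say what these series know about the system.

\begin{theo}
Let $F'$ be an algebraic integrable system with two degrees of freedom. Suppose that

(i) it has a simple focus-focus fibre with the invariant $S$ of the spherical pendulum, or

(ii) its Hamiltonian has the same normal form as the spherical pendulum has at the stable equilibrium or at some Liouville torus.

\noindent
Then the corresponding values $h$ and $j_2$ are algebraic functions of $F'$. If $F'$ is algebraically completely integrable, it is isogenous to the spherical pendulum. If in addition (i) holds and a real algebraic Lagrangian section crosses the regular part of the pinched torus transversally, then the two systems are equivalent near their pinched tori by an algebraic symplectomorphism.
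\end{theo}
\begin{proof}
In case (i) the theorem of V\~u Ng\d{o}c \cite{VN} gives \eqref{eqn:equiv}, and Theorems~\ref{theo:main} and~\ref{theo:isog} apply. As a section for the spherical pendulum take a cotangent fibre close to the north pole. It is transverse to the local unstable manifold, which is a graph over the sphere.

In case (ii) we use that the regular values form a connected set and the fibres are connected. So $K$ continues, up to an affine change of the actions, to the function $h(I_1,j_2)$ above. On the level $h=0$ we have $j_1=-\frac3{16}j_2^2+\dots$. For $j_2>0$ the action $I_1$ is then $-j_1\ln j_2$ plus a function that is analytic at $j_2=0$. This has infinitely many branches, so the level curve is not algebraic. The spherical pendulum has no flat direction, by the proof of Theorem~\ref{theo:isog}. Hence Theorem~\ref{theo:BNF}(a) applies.
\end{proof}

In particular, the complex fibres of an algebraically completely integrable system with either property are open parts of $\C^*$-extensions of elliptic curves isogenous to \eqref{eqn:curve}. A system that linearises on Abelian surfaces therefore has neither property, for any values of its parameters.

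\appendix

\section{Volume of the Tori}\label{app:vol}

\begin{proof}[Proof of Lemma~\ref{lem:vol}]
Take a partition of unity near $L$ subordinate to the large boxes, such that each function is positive at the centre of its box. Then $|\det\tau|$ is a sum of integrals over the components $a$. Within a box the components of a fibre are distinguished by the signs of the hyperbolic $x_i$. The signs that occur on $T_j$ are constant on the connected set $U\cap\R^n$.

By \eqref{eqn:time} the measure on a component is $|\det\partial z/\partial j|$ times a constant multiple of a product measure. Its factors are $\dee x$ (regular), $\dee x/|x|$ (hyperbolic), and $\dee\ln|x|\,\dee\arg x$ (focus-focus). Evaluating the Jacobian and the regular coordinates $y_i$ at $j=0$ changes the integral by $O(t|\ln t|^n)$.

Consider one singular factor, with measure $\dee\mu$, and a smooth function $\varrho$ supported in $|x|,|y|<\delta$. Split the branch of $xy=z$ at $|x|=|y|=|z|^{1/2}$. On the half where $|x|\ge|y|$ we may replace $\varrho(x,z/x)$ by $\varrho(x,0)$, with an error $O(|z|^{1/2})$. Up to an error of the same size the integral over this half is
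\[
   \kappa\,\varrho(0,0)\ln\frac{\delta}{|z|^{1/2}}+\int_{|x|<\delta}\big(\varrho(x,0)-\varrho(0,0)\big)\,\dee\mu .
\]
Here $\kappa=2\pi$ for a focus-focus factor. For a hyperbolic factor $\kappa=1$, and the integral runs over one half-axis. The other half is treated in the same way. Thus
\[
   \int\varrho\,\dee\mu=\kappa\,\varrho(0,0)\ln\frac1{|z|}+\mathcal R(\varrho)+O\big(|z|^{1/2}\|\varrho\|_{C^1}\big),
\]
where $\mathcal R$ is a continuous linear form on $C^1$ that does not depend on $j\in U\cap\R^n$.

Applying this to one singular factor after the other, the integral over the component $a$ becomes a polynomial $Q_a$ in the variables $-\ln|z_k|$, $k\in E_a$, of degree at most one in each. The error is $O(t^{1/2}|\ln t|^n)$. The coefficient of the product of all variables is a positive multiple of the integral of the partition function over the regular coordinates $x_i$, with all other coordinates zero. It is positive, since this function is non-negative and does not vanish at the centre. Finally $-\ln|z_k(tu)|=\lambda-\ln|\ell_k(u)|+O(t)$.
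\end{proof}

\end{document}
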